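\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\proj{\mathbb{P}}
\def\Sph{\mathbb{S}}
\def\mZ{\mathcal{Z}}
\def\mR{\mathcal{R}}
\def\mJ{\mathcal{J}}
\def\mB{\mathcal{B}}
\def\mD{\mathcal{D}}
\def\mI{\mathcal{I}}
\def\Oh{\mathcal{O}}
\def\mchi{\chi^*}
\def\poly{\mathrm{poly}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{\Large\bf Integrated Euler Characteristics and\\
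the Complexity of the Real Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}{\small
{\bf Abstract.\quad} We prove that the dimension of a semialgebraic
subset of $\R^n$, described by $s$ integer polynomials of degree at
most $d$, can be computed deterministically in time $(sd)^{\Oh(n)}$
times a polynomial in the length of the input. The best previous bounds
had exponent $\Oh(k(n-k))$, where $k$ is the dimension. This solves, in
the Turing model, the problem of computing the real dimension within
the bound known for the complex one. The algorithm approximates the
integral of the modified Euler characteristic of the fibres of a
coordinate projection. Its correctness rests on a gap theorem: a
$k$-dimensional algebraic subset of the unit sphere, defined by a
polynomial of degree $d$ and bit-size $\tau$, has a coordinate
projection whose $k$-dimensional volume is at least
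$2^{-\tau d^{\Oh(n)}}$.
}\end{quote}

\section{Introduction}

Whether $s$ polynomial conditions of degree $d$ in $n$ real variables
have a common solution can be decided with $(sd)^{\Oh(n)}$
operations~\cite{BPR06,Ren}. This is polynomial in the classical bound
for the number of connected components, and it serves as the yardstick
for algorithms in real geometry.

After emptiness, the first thing one asks about a solution set is its
dimension. Over $\C$ this question meets the
yardstick~\cite{Chi,GH,Koi97}, since it suffices to cut with generic
affine subspaces. Over $\R$ a generic subspace may miss the set
altogether. The subspaces that meet it can form a tiny open family, and
all known ways of locating this family make the exponent quadratic
in~$n$. The goal of this paper is to remove this loss.
\medskip

\noindent
{\bf 1. The real dimension problem}\qquad
Vorobjov~\cite{Vor} computed the dimension $k$ of a semialgebraic set
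with $(sd)^{\Oh(k(n-k))}$ operations. Basu, Pollack and
Roy~\cite{BPR04} improved the dependence on $s$. For the zero set of one
polynomial, Bannwarth and Safey El Din~\cite{BS} gave a probabilistic
algorithm with exponent $3k(n-k)+\Oh(n)$. Lairez and Safey El
Din~\cite{LS} gave one with exponent $nk+\Oh(n)$ that performs much
better in practice. When $k$ is proportional to $n$ and to $n-k$, all
these bounds are of the form $d^{\Theta(n^2)}$. Whether the real
dimension can be computed within the bound for the complex dimension is
stated as an open problem by Harris, Hauenstein and
Szanto~\cite[\S1]{HHS}.

On the structural side, Koiran~\cite{Koi99} reduced the dimension
problem to the emptiness problem in polynomial time. By recent
work~\cite{Mei,OAI}, both therefore lie in the counting hierarchy.
Koiran's reduction increases the number of variables by more than a
constant factor, so it does not give an exponent linear in $n$.
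\medskip

\noindent
{\bf 2. The main result}\qquad
We study the following problem, with $\dim\emptyset=-1$.

\begin{description}
\item{{\sc Dimension}} ({\em Semialgebraic dimension})\quad
Given $g_1,\ldots,g_s\in\Z[X_1,\ldots,X_n]$ of degree at most $d\ge2$
and bit-size at most $\tau$, and a Boolean formula of length $\ell$ in
the atoms $g_i>0$, $g_i=0$, $g_i<0$, compute the dimension of the set
$S\subseteq\R^n$ that the formula defines.
\end{description}

\begin{theorem}\label{th:main}
A deterministic Turing machine solves {\sc Dimension} in time
$(\ell\tau)^{\Oh(1)}(sd)^{\Oh(n)}$.
\end{theorem}

No smoothness, boundedness or genericity is assumed. For instance, the
dimension of the real zero set of a quartic is found in time
$\tau^{\Oh(1)}2^{\Oh(n)}$, where the earlier algorithms give
$\tau^{\Oh(1)}2^{\Oh(n^2)}$. Under the exponential time hypothesis the
exponent cannot be lowered to $o(n)$ (Remark~\ref{re:eth}). The theorem
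is about bit complexity. The earlier algorithms also apply to
coefficients in any real closed field, and we do not improve on them in
that model.
\medskip

\noindent
{\bf 3. Techniques}\qquad
Our starting point is the method by which B\"urgisser and
Cucker~\cite{BC} placed the Euler characteristic in a counting class.
They use the additivity of the modified Euler characteristic $\mchi$ to
reach a smooth object, and there they count critical points with signs.
The generic parameters this requires are written down blindly, by an
extension of Koiran's witness sequences~\cite{Koi97,Koi99}. Quantifier
elimination is never carried out; it only bounds the size of a
description of the bad parameters.

We apply this method to all the fibres of a projection at once. For a
bounded set $K$ and a set $I$ of $k$ coordinates, let $E_I(K)$ be the
integral over $y\in\R^k$ of $\mchi$ of the fibre above $y$. If
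$\dim K<k$, it vanishes. If $\dim K=k$, it is at least the volume of the
projection of $K$. So we never look for a nonempty fibre. We show
instead that $E_I(K)$ is either zero or not too small, and we
approximate it. There are three steps.

The first is the gap theorem, Theorem~\ref{th:gap}. A $k$-dimensional
compact algebraic set carries a nonzero mod~$2$ homology class of degree
$k$, a fact also exploited in~\cite[Lemma~2.4]{LS}. This class survives
in a neighbourhood of controlled width. A set with small projections can
be pushed inside that neighbourhood onto a set of lower dimension, as in
the deformation arguments of Federer and Fleming~\cite{FF} and
Gromov~\cite{Gro}.

The second step turns $E_I$ into a single integral of a rational
function in $\Oh(n)$ variables. The signed count of critical points
becomes Kronecker's integral~\cite{Kro}. The majority vote of~\cite{BC}
becomes a bound on the measure of the fibres for which the blind choice
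fails.

The third step evaluates this integral. As in Sert\"oz's computation of
periods~\cite{Ser}, we deform its denominator to the Fermat polynomial
and follow a Picard--Fuchs system numerically. The algebraic cost of
such systems is analysed in~\cite{BLS}. Their numerical solution is used
in~\cite{LMS} to approximate volumes, with a bit complexity bound for a
fixed set. We need a bound that is uniform in the input, so we give a
full proof. The loss of precision is controlled by the Hodge metric.
\medskip

\noindent
{\bf 4. Organization of the paper}\qquad
Section~\ref{se:prelim} collects facts on semialgebraic sets, and
Section~\ref{se:generic} treats generic parameters. The gap theorem is
proved in Section~\ref{se:gap}. After recalling some Hodge theory in
Section~\ref{se:hodge}, we approximate rational integrals in
Section~\ref{se:integral} and the numbers $E_I$ in
Section~\ref{se:euler}. Theorem~\ref{th:main} is proved in
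Section~\ref{se:dim}. Section~\ref{se:open} contains final remarks and
open problems.

\section{Preliminaries about semialgebraic sets}\label{se:prelim}

\subsection{Conventions}

Polynomials are encoded densely, and degree bounds are at least $2$.
Since $\binom{nd+n}{n}=d^{\Oh(n)}$, a polynomial of degree $\Oh(nd)$ in
$\Oh(n)$ variables has only $d^{\Oh(n)}$ coefficients. All implied
constants are absolute, and can therefore be built into our algorithms.
We write $[n]=\{1,\ldots,n\}$, $\mZ(f)$ for the real zero set of $f$,
and $\Sph^n$ for the unit sphere of $\R^{n+1}$.

We use some standard facts on $\Z[t]$; see~\cite[Chapters~8, 10]{BPR06}
and~\cite{Pan}. Determinants and adjugates of matrices over $\Z[t]$ are
computable in polynomial time. The nonzero roots of a nonzero
$q\in\Z[t]$, and the differences of its distinct roots, have absolute
value at least $2^{-L}$ with $L$ polynomial in the size of $q$. All
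roots can be approximated to $N$ bits in time polynomial in $N$ and that
size.

\subsection{The integrated Euler characteristic}

For dimension, triangulations and Hardt's triviality theorem we refer
to~\cite{BCR}. The {\em modified Euler characteristic} $\mchi$ is
additive on disjoint unions of semialgebraic sets, is invariant under
semialgebraic homeomorphisms, and equals the Euler characteristic $\chi$
on compact sets; see~\cite{Yao} and~\cite[\S6.3]{BC}. For
$I\subseteq[n]$ let $\pi_I\colon\R^n\to\R^I$ be the coordinate
projection.

\begin{definition}
The {\em integrated Euler characteristic} of a bounded semialgebraic set
$K\subseteq\R^n$ with respect to $I$ is
$$
 E_I(K):=\int_{\R^I}\mchi\big(K\cap\pi_I^{-1}(y)\big)\,dy .
$$
\end{definition}

By Hardt's theorem the integrand takes finitely many values, each on a
semialgebraic set. Clearly $E_I$ is additive. These numbers are
coordinate analogues of the Lipschitz--Killing curvatures;
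cf.~\cite{BK,Lei}. If $\dim K\le|I|$, almost all fibres are finite, and
then $\mchi$ is their cardinality. Hence
\begin{equation}\label{eq:EI}
 \dim K<|I|\ \Rightarrow\ E_I(K)=0,\qquad
 \dim K=|I|\ \Rightarrow\ E_I(K)\ge\vol\pi_I(K).
\end{equation}

\subsection{Some known results}

The first result is the case of one quantifier block of Renegar's
theorem~\cite{Ren}; see also~\cite[Theorem~4.1]{BC}.

\begin{theorem}\label{th:qe}
Let $T\subseteq\R^{k+1}$ be defined by a formula $\exists x\in\R^l\,\phi$,
where $\phi$ is a Boolean combination of at most two sign conditions on
integer polynomials of degree at most $d$ and bit-size at most $\tau$.
Then $T$ is a Boolean combination of sign conditions on $M$ integer
polynomials of degree at most $D$ and bit-size at most $L$, where
$$
 D\le d^{\Oh(l)},\qquad L\le(k+\tau)\,d^{\Oh(l)},\qquad
 \log M\le\Oh\big((k+1)\,l\log d\big).
$$
\end{theorem}

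\begin{theorem}[{\cite[Theorem~13.22]{BPR06}}]\label{th:signs}
Given $g_1,\ldots,g_s$ as in {\sc Dimension}, the sign vectors
$\sigma\in\{-1,0,1\}^s$ that they take on $\R^n$ number $(sd)^{\Oh(n)}$
and can be listed in time $\tau^{\Oh(1)}(sd)^{\Oh(n)}$.
\end{theorem}

The next lemma is~\cite[Proposition~1.6]{Dur} for sufficiently small
$\epsilon$. The general case follows by~\cite[Theorem~3.1]{Mil}.

\begin{lemma}\label{le:durfee}
Let $f\colon\R^n\to[0,\infty)$ be a proper polynomial function without
critical values in $(0,\epsilon]$. Then the inclusion
$\mZ(f)\subseteq\{f\le\epsilon\}$ is a homotopy equivalence.
\end{lemma}

\section{Generic parameters}\label{se:generic}

We need one value of a parameter that behaves like a positive
infinitesimal in most fibres of a family, and that has few enough bits
for a Turing machine. As in~\cite[\S4]{BC}, it depends only on the
format of the family. The number $M$ of Theorem~\ref{th:qe} may have an
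exponent quadratic in $n$, but only its logarithm will matter.

\begin{lemma}\label{le:sublevel}
Let $p\in\Z[Y_1,\ldots,Y_k]$ be nonzero, of degree at most $D$. For
$0<\gamma\le1$ and $R>0$, the set of $y\in[-R,R]^k$ with
$|p(y)|<\gamma^{kD}$ has measure at most $2kD\gamma(2R)^{k-1}$. For
$k=0$ it is empty.
\end{lemma}

\begin{proof}
The case $k=0$ is clear. Let $p_0(Y')$ be the leading coefficient of $p$
with respect to $Y_k$. Suppose that $|p_0(y')|\ge\gamma^{(k-1)D}$, and
that $y_k$ is at distance at least $\gamma$ from the real parts of the
roots of $p(y',\cdot)$. Then $|p(y)|\ge\gamma^{kD}$. The second
condition excludes values of $y_k$ of total length at most $2D\gamma$.
Apply induction to $p_0$, and Fubini's theorem.
\end{proof}

\begin{proposition}\label{pro:generic}
Let $T$ be as in Theorem~\ref{th:qe}, let $n=k+l$, and let $N,\rho$ be
positive integers. Put $T_y=\{u\in\R\mid(y,u)\in T\}$. There is an
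integer $\lambda\le(d^n\tau N\rho)^{\Oh(1)}$, depending only on
$n,d,\tau,N,\rho$, with the following property. For all
$y\in[-2^\rho,2^\rho]^k$ outside a set of measure at most $2^{-N}$, the
set $T_y$ either contains $(0,2^{-\lambda}]$ or is disjoint from it.

For $k=0$ there is no exception, and one can take
$\lambda\le\tau d^{\Oh(n)}$.
\end{proposition}

\begin{proof}
Write each nonzero polynomial of Theorem~\ref{th:qe} as
$h=U^\nu\big(p(Y)+Uh_1(Y,U)\big)$ with $p\ne0$. On the cube times
$[0,1]$ we have $|h_1|\le C:=2^{L+\rho D}(D+1)^{k+1}$. Let $\gamma\le1$
be the largest power of $2$ with
$2MkD\gamma\,2^{(\rho+1)k}\le2^{-N}$. By Lemma~\ref{le:sublevel}, outside
a set of measure at most $2^{-N}$ all the $p$ satisfy
$|p(y)|\ge\gamma^{kD}$. If $2^{-\lambda}C<\gamma^{kD}$, then for such $y$
every $h(y,\cdot)$ has constant sign on $(0,2^{-\lambda}]$. The bounds on
$\lambda$ follow from those on $D$, $L$ and $\log M$.
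\end{proof}

\section{A gap for the volume of projections}\label{se:gap}

We allow the removal of one point from the algebraic set. Later this
will be the point at infinity.

\begin{theorem}\label{th:gap}
Let $F\in\Z[X_1,\ldots,X_n]$ have degree at most $d$ and bit-size at
most $\tau$. Let $V=\mZ(F)\cap\Sph^{n-1}$ and $p\in V$, and let $K$ be a
union of connected components of $V-\{p\}$. If $\dim K=k\ge1$, then
there is $I\subseteq[n]$ with $|I|=k$ and
$$
 \vol\pi_I(K)\ge2^{-\tau d^{\Oh(n)}} .
$$
\end{theorem}

Put $K^+:=K\cup\{p\}$. Since $K$ is open and closed in $V-\{p\}$, the
set $K^+$ is compact. Homology in this section has coefficients in
$\Z/2$.

\begin{lemma}\label{le:class}
The map $H_k(K^+)\to H_k(V)$ is nonzero.
\end{lemma}

\begin{proof}
The Zariski closure $V'\subseteq V$ of $K^+$ is a compact algebraic set
of dimension $k$. Triangulate it so that $p$ is a vertex and $K$ is a
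union of open simplices. By~\cite[Proposition~11.1.1]{BCR}, every
$(k-1)$-simplex is a face of an even number of $k$-simplices.

Let $c\ne0$ be the sum of the $k$-simplices in $K$. Consider a
$(k-1)$-simplex other than $p$. Since $K$ is open and closed in
$V'-\{p\}$, either all or none of the adjacent $k$-simplices occur in
$c$. So $\partial c=0$, or else $k=1$ and $\partial c=p$. The latter is
impossible, because the boundary of a $1$-chain has an even number of
vertices. As $\dim K^+=k$, we get $H_k(K^+)\ne0$.

Finally, $K^+$ and $V-K$ are closed and meet only in $p$. Sending $V-K$
to $p$ therefore retracts $V$ onto $K^+$, and the map in question is
injective.
\end{proof}

\begin{lemma}\label{le:push}
Suppose that $\vol\pi_I(K)<2^{-n}\delta^k$ for all $I$ with $|I|=k$.
Then there is a continuous map $\varphi\colon K^+\to\R^n$ that moves
each coordinate by at most $\delta/2$, and whose image is a
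semialgebraic set of dimension less than $k$.
\end{lemma}

\begin{proof}
Choose $a\in[0,\delta)^n$ uniformly at random. The probability that
$\pi_I(K^+)$ meets the lattice $\pi_I(a)+\delta\Z^I$ is at most
$\delta^{-k}\vol\pi_I(K)<2^{-n}$. Hence for some $a$ this happens for no
$I$ of size $k$. For this $a$, the $k$th smallest of the numbers
$\dist(x_i,a_i+\delta\Z)$ is a positive continuous function of
$x\in K^+$. So it is bounded below by some $\gamma\in(0,\delta/2)$.

Let $\varphi_i\colon\R\to\R$ be the continuous function that sends each
interval $[a_i+\nu\delta+\gamma,\,a_i+(\nu+1)\delta-\gamma]$,
$\nu\in\Z$, to its midpoint, and is affine between these intervals. Then
$|\varphi_i(t)-t|\le\delta/2$. Put
$\varphi(x)=(\varphi_1(x_1),\ldots,\varphi_n(x_n))$. This map is
semialgebraic on bounded sets. For $x\in K^+$, at least $n-k+1$
coordinates of $\varphi(x)$ are midpoints. Thus $\varphi(K^+)$ lies in
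finitely many affine spaces of dimension $k-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gap}]
The polynomial $f=F^2+(\|X\|^2-1)^2$ is proper and nonnegative, with
zero set $V$. Its set of critical values is finite, and is defined by
$\exists x\,(f(x)=u\wedge\|\nabla f(x)\|^2=0)$. By
Proposition~\ref{pro:generic} with no free parameter $y$, this set
misses $(0,\epsilon]$ for some $\epsilon=2^{-\tau d^{\Oh(n)}}$. By
Lemmas~\ref{le:durfee} and~\ref{le:class}, the map
\begin{equation}\label{eq:nonzero}
 H_k(K^+)\to H_k(\{f\le\epsilon\})
\end{equation}
is nonzero.

On the ball of radius $2$, $f$ has a Lipschitz constant $C\ge1$ with
$\log C=\Oh(\tau+d+n\log d)$. Put $\delta=\epsilon/(nC)$. All points
within distance $n\delta$ of $V$ lie in $\{f\le\epsilon\}$. Suppose that
the hypothesis of Lemma~\ref{le:push} holds for this $\delta$. Then the
linear homotopy from the inclusion of $K^+$ to $\varphi$ stays in
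$\{f\le\epsilon\}$. So (\ref{eq:nonzero}) factors through
$H_k(\varphi(K^+))=0$, a contradiction. Hence
$\vol\pi_I(K)\ge2^{-n}\delta^k$ for some $I$ of size $k$.
\end{proof}

\section{Preliminaries from Hodge theory}\label{se:hodge}

\subsection{Residues of rational forms}

Let $n\ge3$ be odd and $m\ge4$ be even. Let $\mR_e$ be the space of
complex forms of degree $e$ in $X_0,\ldots,X_n$, and put
$$
 e_j:=jm-n-1,\qquad e_*:=(n+1)(m-2).
$$
Fix $P\in\mR_m$, with zero set $X\subseteq\proj^n(\C)$ and Jacobian
ideal $\mJ=(\partial_0P,\ldots,\partial_nP)$. To $G\in\mR_{e_j}$,
$j\ge1$, we associate the closed $n$-form
$$
 \omega(G):=(j-1)!\,\frac{G\,\Omega}{P^j},\qquad
 \Omega=\sum_i(-1)^iX_i\,dX_0\wedge\cdots\widehat{dX_i}\cdots\wedge dX_n,
$$
on $\proj^n(\C)-X$. For $j\ge2$ and $H_i\in\mR_{e_j-m+1}$, Griffiths'
reduction formula~\cite{Gri} reads
\begin{equation}\label{eq:reduce}
 \omega\Big(\sum_iH_i\,\partial_iP\Big)\equiv
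 \omega\Big(\sum_i\partial_iH_i\Big)\quad\mbox{modulo exact forms.}
\end{equation}

Suppose now that $X$ is smooth. Let $H$ be the primitive part of
$H^{n-1}(X;\C)$. It carries the Hodge filtration $F^\bullet$ and the
nondegenerate pairing $\langle\alpha,\beta\rangle=\int_X\alpha\wedge\beta$.
The residue $\Res\omega\in H$ is characterized as follows: its integral
over a cycle is $(2\pi i)^{-1}$ times the integral of $\omega$ over the
tube around that cycle. We write $\Hess P$ for the Hessian determinant.

\begin{theorem}\label{th:griffiths}
Let $X$ be smooth.
\begin{description}
\item[(i)] The dimension of $\mR_e/\mJ_e$ does not depend on $P$. The
space $\mR_{e_*}/\mJ_{e_*}$ is a line, spanned by $\Hess P$.
\item[(ii)] For $1\le j\le n$, the map $G\mapsto\Res\omega(G)$ sends
$\mR_{e_j}$ into $F^{n-j}$ and induces an isomorphism
$\mR_{e_j}/\mJ_{e_j}\to F^{n-j}/F^{n-j+1}$.
\item[(iii)] Let $G\in\mR_{e_j}$ and $G'\in\mR_{e_{j'}}$. If $j+j'\le n$,
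then $\langle\Res\omega(G),\Res\omega(G')\rangle=0$. If $j+j'=n+1$ and
$GG'\equiv c\Hess P$ modulo $\mJ$, then
$$
 \langle\Res\omega(G),\Res\omega(G')\rangle
 =\pm(2\pi i)^{n-1}m(m-1)^{n+1}\,c,
$$
with a sign depending only on $n$ and $j$.
\end{description}
\end{theorem}

Part~(i) is due to Macaulay and part~(ii) to Griffiths~\cite{Gri};
see~\cite[Vol.~II, Chapter~6]{Voi}. Part~(iii) is the formula of Carlson
and Griffiths~\cite{CG}. The normalization of its constant is worked out
in~\cite{Vil} for $j=j'$. The other cases differ from this one by a sign
and by the factorials that we have absorbed into $\omega$.

\subsection{The Hodge norm}

The {\em Hodge norm} of $\alpha\in H$ is defined by
$\|\alpha\|^2=\sum_{p,q}|\langle\alpha^{p,q},\overline{\alpha^{p,q}}\rangle|$.
It is the $L^2$-norm of the harmonic representative of $\alpha$ for the
Fubini--Study metric~\cite[Vol.~I, Chapter~6]{Voi}. So it is at most the
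$L^2$-norm of any closed form representing $\alpha$, and
$|\langle\alpha,\beta\rangle|\le\|\alpha\|\,\|\beta\|$.

In a holomorphic family of smooth hypersurfaces, the spaces $H$ form a
polarized variation of Hodge structure, and the pairing is flat. We use
the following form of the distance decreasing property of period maps.
It goes back to Griffiths and Schmid~\cite{GS} and Simpson~\cite{Sim};
the constant is from Sabbah and Schnell~\cite[``Basic estimate'']{SS}.

\begin{theorem}\label{th:basic}
The Higgs field $\theta$ of a polarized variation of Hodge structure of
rank $r$ on $\{0<|z|<1\}$ satisfies, in the Hodge norm,
$$
 \|\theta(\partial_z)\|\le\frac{C_0}{|z|\,\big|\log|z|\big|},\qquad
 C_0=\frac12\binom{r+1}{3}^{1/2}.
$$
\end{theorem}

\begin{corollary}\label{cor:flat}
Let $v\ne0$ be a flat section of a polarized variation of Hodge
structure of rank $r$ on the disc $|t-t_0|<\varrho$. Then
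$\big|d\log\|v\|\big|\le2r^2|dt|/\varrho$ at $t_0$.
\end{corollary}

\begin{proof}
Use the coordinate $z=(t-t_0-\varrho/4)/(\mathrm e\varrho/4)$. Its unit
disc lies in the given one, and $|z|=1/\mathrm e$ at $t_0$. This gives
$\|\theta(\partial_t)\|\le4C_0/\varrho\le r^2/\varrho$ at $t_0$. The flat
connection is the sum of a metric connection and $\theta+\theta^*$.
Hence $\big|d\log\|v\|\big|\le2\|\theta(\partial_t)\|\,|dt|$.
\end{proof}

\section{Complexity of a rational integral}\label{se:integral}

We keep the notation of Section~\ref{se:hodge}. The hypersurface defined
by $P$ may now be singular.

\begin{theorem}\label{th:integral}
Let $P\in\mR_m$ and $G\in\mR_{e_j}$, $1\le j\le n$, have integer
coefficients of bit-size at most $\tau$. Suppose that $P\ge2^{-\tau}$ on
$\Sph^n$. Then $\int_{\Sph^n}G/P^j$ can be computed within $2^{-N}$ in
time $(m^n\tau N)^{\Oh(1)}$.
\end{theorem}

In this section $\poly$ stands for any bound $(m^n\tau N)^{\Oh(1)}$. A
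number or matrix is {\em moderate} if its norm is at most $2^{\poly}$.
An element of $\Z[t]$ is {\em short} if its degree and bit-size are at
most $\poly$. A product of $\poly$ moderate factors is moderate.

\subsection{A differential system}

Put $\Phi=X_0^m+\cdots+X_n^m$ and $P_t=(1-t)\Phi+tP$. The objects
attached to $P_t$ receive a subscript $t$. Call a monomial
{\em reduced} if all its exponents are at most $m-2$. Let $\mB$ be the
set of reduced monomials with degree in $\{e_1,\ldots,e_n\}$, and let
$r=|\mB|\le m^{n+1}$.

We do the reduction with Macaulay matrices, as in~\cite{Lau}. For
$0\le e\le e_{n+1}$, define a linear map $M_e(t)\colon\mR_e\to\mR_e$ as
follows. It fixes the reduced monomials. It sends any other monomial
$X^a$ to $X^aX_i^{1-m}\partial_iP_t$, where $i$ is the first index with
$a_i\ge m-1$. These matrices have $m^{\Oh(n)}$ rows, and $M_e(0)$ is
diagonal with entries $1$ and $m$. Thus
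$$
 q(t):=\prod_{e=0}^{e_{n+1}}\det M_e(t)
$$
is short, is computable in time $\poly$, and satisfies $q(0)\ne0$. Let
$\Lambda\subseteq\C$ be its set of roots.

\begin{lemma}\label{le:system}
\begin{description}
\item[(i)] For $t\notin\Lambda$ the hypersurface $X_t$ is smooth, and the
classes $\alpha_b(t):=\Res\omega_t(b)$, $b\in\mB$, form a basis of $H_t$.
\item[(ii)] Given an integer form $G\in\mR_{e_j}$ of bit-size $\poly$,
with $j\le n+1$, one can compute in time $\poly$ short polynomials
$c_b(G)$ such that, for $t\notin\Lambda$,
$$
 \omega_t(G)\equiv\sum_{b\in\mB}\frac{c_b(G)(t)}{q(t)}\,\omega_t(b)
 \quad\mbox{modulo exact forms.}
$$
\end{description}
\end{lemma}

\begin{proof}
Inverting $M_e(t)$ writes any form of degree $e$ as a combination of
reduced monomials plus $\sum_iH_i\partial_iP_t$. There are no reduced
monomials of degree $e_{n+1}>e_*$. So all $X_i^{e_{n+1}}$ lie in
$\mJ_t$, and $X_t$ is smooth. The reduced monomials of degree $e$ span
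$\mR_e/(\mJ_t)_e$, and for $t=0$ they form a basis. Part~(i) now follows
from Theorem~\ref{th:griffiths}(i) and~(ii).

For~(ii), alternate this decomposition with (\ref{eq:reduce}), in the
degrees $e_j,e_{j-1},\ldots,e_1$. In degree $e_1<m-1$ all monomials are
reduced, so the process stops. Each matrix $M_e$ is inverted at most
once, so $q$ is a common denominator. The numerators come from at most
$n+1$ multiplications by adjugate matrices, and are short.
\end{proof}

We have $\partial_t\,\omega_t(b)=\omega_t((\Phi-P)b)$. Let $A(t)$ be the
$r\times r$ matrix with entries $A_{bb'}=c_{b'}((\Phi-P)b)/q$, and
consider the system
\begin{equation}\label{eq:ode}
 Y'=A(t)\,Y .
\end{equation}
By Lemma~\ref{le:system}, the Gauss--Manin derivative of $\alpha_b$ is
$\sum_{b'}A_{bb'}\alpha_{b'}$. So on any disc missing $\Lambda$, the
solutions of (\ref{eq:ode}) are exactly the vectors
$(\langle\alpha_b,v\rangle)_b$ with $v$ a flat section of $H_t$.

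For $0\le\re t\le1$ we have
$\re P_t\ge\min\{2^{-\tau},(n+1)^{-m/2}\}$ on $\Sph^n$. Therefore
$$
 Y_b(t):=\int_{\Sph^n}\omega_t(b),\qquad
 \mI(t):=\int_{\Sph^n}\omega_t(G)
$$
are holomorphic near this strip, and $\mI'$ is moderate on it. As
$\Omega$ restricts to the volume form of $\Sph^n$, the integral we want
is $\mI(1)/(j-1)!$. By Stokes' theorem, off $\Lambda$ the vector
$Y=(Y_b)$ solves (\ref{eq:ode}), and
\begin{equation}\label{eq:target}
 \mI=\sum_b c_b(G)\,Y_b/q .
\end{equation}

Choose $\eta=2^{-\poly}\le1/2$, a power of $2$, such that:
\begin{itemize}
\item every $z\in\Lambda$ has $|z|\ge2\eta$, and either $z$ is real or
$|\im z|\ge2\eta$;
\item $|\mI(t_*)-\mI(1)|\le2^{-N-1}$, where $t_*:=1+i\eta$.
\end{itemize}
This is possible because $\Lambda$ is stable under conjugation and
$0\notin\Lambda$. Put $\varrho(t):=\min\{1,\dist(t,\Lambda)\}$. On the
segment $[0,t_*]$, real roots are at distance at least $\eta^2$ and the
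other roots at distance at least $\eta$. So $\varrho\ge\eta^2$ there.

\subsection{Growth of the solutions}

The entries of $A$ are moderate on the segment, but Gronwall's
inequality only bounds the solutions by the exponential of a moderate
number. The Hodge norm gives a moderate bound. We work in the region
$$
 \mD:=\{t\in\C\mid |t|\le2,\ \varrho(t)\ge\eta^2/2\}.
$$
Factoring into linear factors shows that
\begin{equation}\label{eq:short}
 \mbox{if $p$ is short and has no root outside $\Lambda$, then $1/p$ is
 moderate on $\mD$.}
\end{equation}

\begin{lemma}\label{le:upper}
The norms $\|\alpha_b(t)\|$ are moderate on $\mD$.
\end{lemma}

\begin{proof}
Let $\widehat X=\{x\in\C^{n+1}\mid\|x\|=1,\ P_t(x)=0\}$. By
(\ref{eq:short}) and Cramer's rule, we have identities
$X_i^{e_{n+1}}=\sum_\nu H_{i\nu}\partial_\nu P_t$ with moderate
coefficients. Some coordinate of a unit vector has absolute value at
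least $(n+1)^{-1/2}$. Hence $1/\|\nabla P_t\|$ is moderate on
$\widehat X$. So the vector field
$$
 w(x):=\overline{\nabla P_t(x)}\,/\,\|\nabla P_t(x)\|^2
$$
and its first derivatives are moderate on $\widehat X$. Put
$\psi(x,u)=x+u\,w(x)$ for $u\in\C$. Since $d_xP_t(w(x))=1$, Taylor's
formula gives $\rho>0$, with $1/\rho$ moderate, such that
$$
 \|u\,w(x)\|\le1/2,\qquad |P_t(\psi(x,u))|\ge|u|/2
 \qquad(x\in\widehat X,\ |u|\le\rho).
$$

For $|\zeta|=1$ we have $\psi(\zeta x,\zeta^mu)=\zeta\psi(x,u)$. The
quotient of $\widehat X\times\{|u|=\rho\}$ by this action is a circle
bundle over $X_t$, and $\psi$ maps it to $\proj^n(\C)-X_t$. Shrinking
$\rho$ is a homotopy, within the complement of $X_t$, to the boundary of
a tubular neighbourhood. Hence integration along the fibres yields a
closed form on $X_t$ representing $\alpha_b(t)$. Its lift to
$\widehat X$ is
$$
 \frac1{2\pi i}\oint_{|u|=\rho}\psi^*\omega_t(b).
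$$
The differential of $\psi$ is moderate, and so are the coefficients of
$\omega_t(b)$ on the image of $\psi$. Thus the lift has moderate
pointwise norm. The map $\widehat X\to X_t$ is a Riemannian submersion,
and $X_t$ has volume $m\pi^{n-1}/(n-1)!$. So the representative has
moderate $L^2$-norm.
\end{proof}

\begin{lemma}\label{le:lower}
The matrix $\Pi(t):=(\langle\alpha_b(t),\alpha_{b'}(t)\rangle)_{b,b'}$
has a moderate inverse on $\mD$.
\end{lemma}

\begin{proof}
The entries of $\Pi$ are moderate by Lemma~\ref{le:upper}. By Cramer's
rule it suffices to show that $1/\det\Pi$ is moderate.

There is just one reduced monomial of degree $e_*$. For a form $G'$ of
that degree, let $\kappa(G')$ be the coefficient of this monomial in
$\det M_{e_*}\cdot M_{e_*}^{-1}G'$. For $t\notin\Lambda$ we then have
$h:=\kappa(\Hess P_t)\ne0$ and
$G'\equiv(\kappa(G')/h)\Hess P_t$ modulo $\mJ_t$. The polynomial $h$ is
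short, and so is $\kappa(G')$ for a monomial $G'$.

Group $\mB$ by degrees. By Theorem~\ref{th:griffiths}(iii), $\Pi$ is
block triangular with respect to the antidiagonal $j+j'=n+1$. The blocks
on the antidiagonal are square, because $e_j+e_{j'}=e_*$. Consequently
$$
 \det\Pi=\pm\big((2\pi i)^{n-1}m(m-1)^{n+1}\big)^r\,p/h^r,
$$
where $p$ is the product of the determinants of the corresponding blocks
$(\kappa(bb'))$. The polynomial $p$ is short. It has no root outside
$\Lambda$, since the pairing is nondegenerate. Now apply
(\ref{eq:short}).
\end{proof}

\begin{proposition}\label{pro:transition}
Let $t_0\in[0,t_*]$, and let $T(t,t_0)$ be the matrix solution of
(\ref{eq:ode}) that equals the identity at $t_0$. Then $T(t,t_0)$ is
moderate on the disc $|t-t_0|\le\varrho(t_0)/2$.
\end{proposition}

\begin{proof}
The disc lies in $\mD$. Write a column of $T$ as
$(\langle\alpha_b,v\rangle)_b$ with $v$ flat. The coordinates of $v(t_0)$
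in the basis $(\alpha_b(t_0))$ form a column of $\Pi(t_0)^{-1}$. So
$\|v(t_0)\|$ is moderate by Lemmas~\ref{le:upper} and~\ref{le:lower}. On
the disc we have $\varrho\ge\varrho(t_0)/2$. Integrating
Corollary~\ref{cor:flat} along a radius gives
$\|v(t)\|\le\exp(2r^2)\|v(t_0)\|$. Finally,
$|\langle\alpha_b(t),v(t)\rangle|\le\|\alpha_b(t)\|\,\|v(t)\|$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:integral}}

{\em Initial values.} Let $b=X^a\in\mB$. Computing
$\int_{\R^{n+1}}x^a\exp(-\Phi(x))\,dx$ in polar coordinates gives
$$
 Y_b(0)=m\prod_{i=0}^n\int_\R u^{a_i}\exp(-u^m)\,du .
$$
A factor vanishes for odd $a_i$, and equals $(2/m)\Gamma((a_i+1)/m)$ for
even $a_i$. These values are computable to $\poly$ bits in time $\poly$.
Indeed, for $0<z<1$ and $C\ge1$, $\Gamma(z)$ differs by at most
$\exp(-C)$ from $C^z\sum_\nu(-C)^\nu/(\nu!\,(z+\nu))$.

{\em Subdivision.} Using approximations to the roots of $q$, construct
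points $t_\nu=\xi_\nu t_*$ with $0=\xi_0<\cdots<\xi_L=1$. We take
$\xi_{\nu+1}-\xi_\nu$ to be a power of $2$ between $\varrho(t_\nu)/32$
and $\varrho(t_\nu)/8$, except that the last step may be shorter. The
$t_\nu$ have bit-size $\poly$, and
$|t_{\nu+1}-t_\nu|\le\varrho(t_\nu)/4$. Every step but the last
contributes at least $1/64$ to
$$
 \int_0^1\frac{d\xi}{\varrho(\xi t_*)}\le
 1+\sum_{z\in\Lambda}\int_0^1\frac{d\xi}{\max\{\eta^2,|\xi-\re z|\}}
 \le1+\big(2+4\ln(1/\eta)\big)\deg q .
$$
Hence $L\le\poly$.

{\em One step.} The $\mu$th derivative of $T(t,t_\nu)$ at $t_\nu$ is
$(B_\mu/q^\mu)(t_\nu)$, where $B_0$ is the identity matrix and
$$
 B_{\mu+1}=qB_\mu'-\mu q'B_\mu+B_\mu\cdot(qA).
$$
For $\mu\le\poly$ the entries of $B_\mu$ are short. So the Taylor
polynomial of order $\mu$ can be computed exactly in time $\poly$. Let
$C\ge1$ be the moderate bound of Proposition~\ref{pro:transition}. By
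Cauchy's estimate, the value of this polynomial at $t_{\nu+1}$ differs
from $T(t_{\nu+1},t_\nu)$ by at most $C2^{-\mu}$.

{\em The product.} We have
$Y(t_*)=T(t_L,t_{L-1})\cdots T(t_1,t_0)\,Y(0)$. Multiplying the
approximations exactly takes time $\poly$. The error in the matrix
product is at most $L(2C)^L2^{-\mu}$. The factor $L(2C)^L$ is moderate.
So are $Y(0)$ and, by (\ref{eq:short}), the coefficients in
(\ref{eq:target}) at $t_*$. Hence $\mu=\poly$, and $\poly$ bits of
$Y(0)$, suffice to obtain $\mI(t_*)$ within $2^{-N-1}$. By the choice of
$\eta$, this gives $\mI(1)$ within $2^{-N}$.\qed

\section{Complexity of the integrated Euler characteristic}
\label{se:euler}

\begin{theorem}\label{th:euler}
Let $F\in\Z[X_1,\ldots,X_n]$ have degree at most $d$ and bit-size at
most $\tau$, and suppose that $\mZ(F)$ lies in the open ball of radius
$2^\tau$. Let $I\subseteq[n]$ have even cardinality $k\ge2$. Then
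$E_I(\mZ(F))$ can be computed within $2^{-N}$ in time
$(d^n\tau N)^{\Oh(1)}$.
\end{theorem}

The parity condition only serves to make the integrand below rational.
In this section, $\poly$ and ``moderate'' refer to $d^n\tau N$.

\subsection{Counting critical points by an integral}

Let $l$ be odd, $j=(l+1)/2$, and $c_l=\vol\Sph^l=2\pi^j/(j-1)!$. For a
real polynomial $h$ in $l$ variables put
\begin{equation}\label{eq:QJ}
 \Psi=(h,\partial_1h,\ldots,\partial_lh),\qquad Q=\|\Psi\|^2,\qquad
 J=\det(\Psi,\partial_1\Psi,\ldots,\partial_l\Psi).
\end{equation}
Part~(ii) of the next lemma is Kronecker's formula~\cite{Kro}.

\begin{lemma}\label{le:kronecker}
Let $h$ have leading form $\|x\|^\delta$, with $\delta\ge2$ even.
\begin{description}
\item[(i)] We have $\int_{\{Q>0\}}|J|/Q^j\,dx\le c_l\,\delta^{l+1}$.
\item[(ii)] If $Q>0$ on $\R^l$, then
$\int_{\R^l}J/Q^j\,dx=-c_l\,\chi(\{h\le0\})$.
\end{description}
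\end{lemma}

\begin{proof}
The form $J/Q^j\,dx$ is the pullback of the volume form of $\Sph^l$
under $u=\Psi/\|\Psi\|$. A regular preimage $x$ of $v\in\Sph^l$ gives a
nondegenerate solution $(x,\lambda)$ of the $l+1$ equations
$\Psi(x)=\lambda v$. By B\'ezout's theorem there are at most
$\delta^{l+1}$ of these. The area formula yields~(i).

In the case of~(ii), $u$ extends continuously to $\R^l\cup\{\infty\}$,
with $u(\infty)=(1,0,\ldots,0)$. By the area formula the integral is
$c_l\deg u$. Subtract from $h$ a sufficiently small linear form. This
keeps $Q$ positive, changes $u$ by a homotopy, and preserves the
diffeomorphism type of $\{h\le0\}$. By Sard's theorem we may therefore
assume that $h$ is a Morse function.

The preimages of $(-1,0,\ldots,0)$ are the critical points of $h$ with
$h<0$. At such a point, of index $\nu$, we have
$J=h\det(\partial_i\partial_{i'}h)$, which has sign $-(-1)^\nu$. By Morse
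theory~\cite[Theorem~3.5]{Mil}, the sum of these signs is
$-\chi(\{h\le0\})$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:euler}}

{\em A normal form.} Put $\delta=4d$. Choose $e\in\{n,n+1\}$ so that
$l:=n-k+1+e$ is odd; note that $l>k$. With new variables
$W_0,\ldots,W_e$, let
$$
 f:=F^2+\sum_{i=1}^eW_i^2+
 \Big(\|X\|^2+\sum_{i=0}^eW_i^2-4^\tau\Big)^{\delta/2}.
$$
This polynomial has $n':=k+l\le2n+2$ variables, and $n'$ is odd. We write
them as $z=(y,x)$, where $y\in\R^k$ consists of the coordinates in $I$.
We have $f\ge0$, and the leading form of $f$ is $\|z\|^\delta$. The set
$V=\mZ(f)$ consists of two disjoint copies of $\mZ(F)$, distinguished by
the sign of $W_0$. Writing $V_y$ for its fibres, we get
$$
 2E_I(\mZ(F))=\int_{\R^k}\chi(V_y)\,dy .
$$

For $0<\epsilon\le1$ let $h=f-\epsilon$. Form $Q$ and $J$ as in
(\ref{eq:QJ}), differentiating with respect to $x$ only. Expanding the
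determinant shows that
\begin{equation}\label{eq:degJ}
 \deg J\le\delta+l(\delta-2)=\delta(l+1)-2l\le\delta(l+1)-n'-1 .
\end{equation}
We will choose $\epsilon$ and $\eta$, both of the form $2^{-\poly}$, so
that
\begin{equation}\label{eq:approx}
 \Big|\int_{\R^{n'}}\frac{J}{(Q+\eta)^j}\,dz+2c_l\,E_I(\mZ(F))\Big|
 \le c_l\,2^{-N}.
\end{equation}

{\em The tail.} The coefficients of $h$ and $J$ are moderate, uniformly
in $\epsilon$. So there is a moderate $R=2^\rho$, independent of
$\epsilon$, such that $h(z)\ge\|z\|^\delta/2$ for $\|z\|\ge R$. By
(\ref{eq:degJ}), in this range $|J|/Q^j$ is at most a moderate multiple
of $\|z\|^{-n'-1}$. Enlarging $R$ by a moderate factor, we may assume
that the integral of $|J|/Q^j$ over $\|z\|\ge R$ is at most
$c_l2^{-N-2}$. For $y\notin[-R,R]^k$ the fibre $V_y$ is empty. These $y$
therefore contribute at most $c_l2^{-N-2}$ to the error in
(\ref{eq:approx}).

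{\em The parameters.} Put $\beta=2^{-N-4}\delta^{-l-1}$. Apply
Proposition~\ref{pro:generic} to the formula
$$
 \exists x\ \big(f(y,x)=u\ \wedge\ \|\nabla_xf(y,x)\|^2=0\big).
$$
Its fibres are finite by Sard's theorem, so they contain no interval. We
obtain $\epsilon=2^{-\poly}$ such that $f(y,\cdot)$ has no critical value
in $(0,\epsilon]$, for all $y\in[-R,R]^k$ outside a set of measure at
most $\beta$. For such $y$, Lemma~\ref{le:durfee} gives
$\chi(\{h(y,\cdot)\le0\})=\chi(V_y)$. Moreover $Q(y,\cdot)$ has no zero,
and being proper it has a positive minimum.

With $\epsilon$ now fixed, apply Proposition~\ref{pro:generic} to
$\exists x\,(Q(y,x)\le u)$, after clearing denominators. For the $y$ just
considered, the fibre contains no interval of the form $(0,\kappa]$. So
we obtain $\kappa=2^{-\poly}$ such that $Q(y,\cdot)>\kappa$, after
discarding a further set of measure at most $\beta$. Call the remaining
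$y$ {\em good}. Let $\eta$ be the largest power of $2$ with
$j\eta/\kappa\le\beta(2R)^{-k}$.

{\em The error.} Put
$$
 \Delta(y):=\Big|\int_{\R^l}\frac{J}{(Q+\eta)^j}\,dx+c_l\,\chi(V_y)\Big|.
$$
For good $y$ we have $0\le1-(Q/(Q+\eta))^j\le j\eta/\kappa$. By both
parts of Lemma~\ref{le:kronecker},
$\Delta(y)\le c_l\delta^{l+1}j\eta/\kappa$.

For arbitrary $y$ we have $\Delta(y)\le2c_l\delta^{l+1}$. To bound the
integral, use Lemma~\ref{le:kronecker}(i) and the fact that $J$ vanishes
where $Q$ does. To see that $|\chi(V_y)|\le\delta^{l+1}$, apply
Lemmas~\ref{le:durfee} and~\ref{le:kronecker} to $f(y,\cdot)-\epsilon'$
for a sufficiently small $\epsilon'>0$.

The integral of $\Delta$ over the cube is thus at most
$5\beta c_l\delta^{l+1}=\frac5{16}c_l2^{-N}$. Together with the tail
estimate, this proves (\ref{eq:approx}).

{\em Evaluation.} Put $m=2\delta$. Let $P$ be the homogenization of
$Q+\eta$, which has degree $m$. By (\ref{eq:degJ}) we can homogenize $J$
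to a form $G$ of degree $jm-n'-1$. This degree is even. Central
projection of the two hemispheres onto $\R^{n'}$ gives
$$
 \int_{\Sph^{n'}}\frac{G}{P^j}=2\int_{\R^{n'}}\frac{J}{(Q+\eta)^j}\,dz .
$$
We have $Q+\eta\ge\eta$ for $\|z\|\le R$, and $Q\ge\|z\|^m/4$ for
$\|z\|\ge R$. Hence $Q+\eta\ge2^{-\poly}(1+\|z\|^2)^{m/2}$ everywhere,
which means that $P\ge2^{-\poly}$ on $\Sph^{n'}$.

The forms $P$ and $G$ have $d^{\Oh(n)}$ coefficients, of bit-size
$\poly$. They are computable in time $\poly$; for $J$, use expansion by
minors, which involves $2^{\Oh(l)}$ subdeterminants. After clearing
denominators, Theorem~\ref{th:integral} evaluates the integral to
$\poly$ bits in time $\poly$. Since $1/c_l$ is moderate,
(\ref{eq:approx}) gives the result.\qed

\section{Complexity of the dimension}\label{se:dim}

It remains to pass from semialgebraic sets to compact algebraic sets.
The usual device of one new variable per inequality is not available,
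because it would put $s$ into the exponent. We use the additivity of
$E_I$ instead.

\subsection{Separating sign conditions}

For a sign vector $\sigma$ and a set $A$ of indices, write
$\sigma^A=\prod_{i\in A}\sigma_i$. The following lemma is the linear
algebra behind the sign determination algorithm of Ben-Or, Kozen and
Reif~\cite{BKR}.

\begin{lemma}\label{le:interpolate}
Given $\Sigma'\subseteq\{-1,1\}^\mu$ and $\sigma\in\Sigma'$, one can
compute in polynomial time a family of $|\Sigma'|$ sets
$A\subseteq[\mu]$ and rational numbers $c_A$ with the following
property. For $\sigma'\in\Sigma'$, the sum $\sum_Ac_A\sigma'^A$ is $1$ if
$\sigma'=\sigma$, and $0$ otherwise.
\end{lemma}

\begin{proof}
Let $L_i$ be the span of the functions $\sigma'\mapsto\sigma'^A$ on
$\Sigma'$ with $A\subseteq[i]$. Then $L_{i+1}=L_i+\sigma'_{i+1}L_i$. So a
basis of $L_{i+1}$ consisting of such functions is obtained from one of
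$L_i$ by Gaussian elimination on at most $2|\Sigma'|$ vectors. The space
$L_\mu$ contains all functions on $\Sigma'$. It remains to solve a linear
system whose matrix has entries $\pm1$.
\end{proof}

\subsection{Compactifying a sign condition}

Let $\Sigma$ be the list of Theorem~\ref{th:signs}. For
$\sigma\in\Sigma$, let $C_\sigma\subseteq\R^n$ be the set where the $g_i$
have signs $\sigma$.

\begin{proposition}\label{pro:test}
Let $\sigma\in\Sigma$ and $1\le\kappa\le n$, and suppose that
$\dim C_\sigma\le\kappa$. One can decide whether $\dim C_\sigma=\kappa$
in time $\tau^{\Oh(1)}(sd)^{\Oh(n)}$.
\end{proposition}

\begin{proof}
Choose $e\in\{0,1\}$ so that $k:=\kappa+e$ is even, and put $n'=n+e+1$.
In $\R^{n'}=\R^n\times\R^e\times\R$, with last coordinate $Z$, consider
the zero set of
$$
 F:=\sum_{\sigma_i=0}g_i^2+\Big(Z\prod_{\sigma_i\ne0}g_i-1\Big)^2 .
$$
Let $\Sigma'$ consist of the elements of $\Sigma$ that have their zeros
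in the same positions as $\sigma$. Then $\mZ(F)$ is the disjoint union,
over $\sigma'\in\Sigma'$, of semialgebraically homeomorphic copies of
$C_{\sigma'}\times\R^e$. Each copy is cut out of $\mZ(F)$ by strict
inequalities. So each is open in $\mZ(F)$, and hence also closed.

Identify $\R^{n'}$ with $\Sph^{n'}-\{p\}$, where $p=(1,0,\ldots,0)$, by
stereographic projection. For a polynomial $h$ on $\R^{n'}$ put
$$
 \widehat h(U):=(1-U_0)^{1+\deg h}\,
 h\Big(\frac{U_1}{1-U_0},\ldots,\frac{U_{n'}}{1-U_0}\Big).
$$
This polynomial vanishes at $p$, and has the sign of $h$ on the rest of
the sphere. Let $V=\mZ(\widehat F)\cap\Sph^{n'}$, and let
$K_{\sigma'}\subseteq V$ be the copy of $C_{\sigma'}\times\R^e$. Then
$K_\sigma$ is a union of connected components of $V-\{p\}$, and has
dimension $\dim C_\sigma+e\le k$.

The polynomial $\widehat F$ has degree $\Oh(sd)$ and bit-size
$\tau(nsd)^{\Oh(1)}$. By Theorem~\ref{th:gap} and (\ref{eq:EI}), there is
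an explicit $\gamma=2^{-\tau(sd)^{\Oh(n)}}$ such that:
\begin{itemize}
\item if $\dim C_\sigma<\kappa$, then $E_I(K_\sigma)=0$ for all $I$ of
size $k$;
\item if $\dim C_\sigma=\kappa$, then $E_I(K_\sigma)\ge\gamma$ for some
$I$ of size $k$.
\end{itemize}
It therefore suffices to compute $E_I(K_\sigma)$ within $\gamma/3$ for
each of the at most $2^{n'+1}$ sets $I$.

For $A\subseteq\{i\mid\sigma_i\ne0\}$, let $h_A=\prod_{i\in A}g_i$ and
$$
 V_A:=\{(u,w)\in V\times\R\mid w^2=\widehat{h_A}(u)\}.
$$
The part of $V_A$ above $K_{\sigma'}$ is empty if $\sigma'^A=-1$. It
consists of two copies of $K_{\sigma'}$ if $\sigma'^A=1$. Above $p$ there
is one point. These identifications commute with $\pi_I$, so by
additivity
$$
 E_I(V_A)-E_I(V)=\sum_{\sigma'\in\Sigma'}\sigma'^A\,E_I(K_{\sigma'}).
$$
Apply Lemma~\ref{le:interpolate} to the nonzero coordinates of the
vectors in $\Sigma'$. This gives
\begin{equation}\label{eq:comb}
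 E_I(K_\sigma)=\sum_Ac_A\big(E_I(V_A)-E_I(V)\big).
\end{equation}
The number of terms and the bit-size of the $c_A$ are $(sd)^{\Oh(n)}$.

By taking sums of squares, $V$ and each $V_A$ are zero sets of single
integer polynomials. These have at most $n+4$ variables, degree
$\Oh(sd)$, and bit-size $\tau(nsd)^{\Oh(1)}$. The sets lie in a ball of
radius $2^{\tau(nsd)^{\Oh(1)}}$. We need the terms of (\ref{eq:comb}) to
$\tau(sd)^{\Oh(n)}$ bits. Theorem~\ref{th:euler} supplies them in the
stated time.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

We use the following algorithm.

\begin{center}
\begin{minipage}{5in}
\begin{tabbing}
nn\=nn\=\kill
{\bf input} $g_1,\ldots,g_s$ and a Boolean formula\\
compute the list $\Sigma$ of Theorem~\ref{th:signs}\\
let $\Sigma_S$ be the set of $\sigma\in\Sigma$ that satisfy the formula\\
{\bf if} $\Sigma_S=\emptyset$ {\bf return} $-1$\\
{\bf for} $\kappa=n$ {\bf down to} $1$\\
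\>{\bf for each} $\sigma\in\Sigma_S$\\
\>\>{\bf if} the test of Proposition~\ref{pro:test} accepts
$(\sigma,\kappa)$ {\bf return} $\kappa$\\
{\bf return} $0$
\end{tabbing}
\end{minipage}
\end{center}

The set $S$ is the union of the nonempty sets $C_\sigma$ with
$\sigma\in\Sigma_S$. So $\dim S$ is the largest of their dimensions. By
descending induction, all these dimensions are at most $\kappa$ when the
loop reaches $\kappa$. Hence every call satisfies the hypothesis of
Proposition~\ref{pro:test}, and the output is $\dim S$. There are
$(sd)^{\Oh(n)}$ evaluations of the formula and $(sd)^{\Oh(n)}$ calls. The
total time is $(\ell\tau)^{\Oh(1)}(sd)^{\Oh(n)}$.\qed

\section{Final remarks and open problems}\label{se:open}

\begin{remark}\label{re:eth}
A $3$-CNF formula in $n$ variables is satisfiable if and only if an
easily constructed polynomial has a real zero. Take the sum of the
squares of the $X_i^2-X_i$ and of the cubic polynomials encoding the
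clauses. It has $n$ variables, degree at most $6$, and bit-size
$\Oh(\log n)$. So Theorem~\ref{th:main} with $o(n)$ in place of $\Oh(n)$
would contradict the exponential time hypothesis~\cite{IP}. We have not
tried to optimize the constant in the exponent, and we make no claim of
practical efficiency.
\end{remark}

We end with three questions that our proof leaves open.

\begin{problem}
Can the dimension be computed with $(sd)^{\Oh(n)}$ arithmetic operations
and comparisons when the coefficients lie in an arbitrary real closed
field? In our algorithm the number of such operations grows with $\tau$.
\end{problem}

\begin{problem}
Does Theorem~\ref{th:main} extend to sets defined by existential
formulas, with $n$ counting all the variables? Theorem~\ref{th:gap}
gives some large coordinate projection, but not a prescribed one.
\end{problem}

\begin{problem}
Can one find, within the same time bound, a point of $S$ near which $S$
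is a manifold of dimension $\dim S$?
\end{problem}

\end{document}
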